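# A Γ-convergence result for domain patterns in thin-film micromagnetics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study soft ferromagnetic thin films in the regime where vortices are much cheaper than walls, so that their number is not bounded. Let $\eta$ be the size of the Néel wall core. We prove that the energy, multiplied by $\eta|\log\eta|^{3/2}$, Γ-converges along subsequences to a line energy on solutions of the eikonal equation. The density is given by a cell formula and is quadratic in the wall angle, whereas the cost of a Néel wall is quartic. The result holds on every simply connected $C^{1,1}$ cross-section and requires no $BV$ regularity of the limit. It also holds for the full three-dimensional micromagnetic energy.

## 1 Introduction

Domain theory describes a soft thin film by a divergence-free unit vector field, and selects among such fields by an energy carried by their discontinuity lines. Our aim is to derive this description from micromagnetics.

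Let $\Omega\subset\mathbb R^2$ be a bounded simply connected $C^{1,1}$ domain with outer normal $\nu$. For $m=(m',m_3)\in H^1(\Omega,S^2)$ with $m'\cdot\nu=0$ on $\partial\Omega$, Ignat and Otto [IO2] consider
$$E_{\varepsilon,\eta}(m)=\int_\Omega|\nabla m|^2dx+\frac1{\varepsilon^2}\int_\Omega m_3^2\,dx+\frac1\eta\|\nabla\cdot m'\|^2_{\dot H^{-1/2}(\mathbb R^2)},$$
where $m'$ is extended by zero. We set $E_{\varepsilon,\eta}=+\infty$ for all other $m$. As $\varepsilon,\eta\to0$, one expects
$$m=(\nabla^\perp u,0),\qquad|\nabla u|=1\ \text{in }\Omega,\qquad u=0\ \text{on }\partial\Omega.\tag{1}$$
The distance to $\partial\Omega$ gives the Landau state, but (1) has many other solutions.

A Néel wall of angle $2\theta$ costs $\pi(1-\cos\theta)^2/(\eta|\log\eta|)$ per unit length. It is optimal when vortices are excluded: see DeSimone, Knüpfer and Otto [DKO], Ignat and Otto [IO1], and Côte, Ignat and Miot [CIM]. In [IO2], compactness is proved when the energy allows for only one vortex or two boundary vortices. This forces $\varepsilon$ to be exponentially small in terms of $\eta$.

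If $\varepsilon$ is a power of $\eta$, a vortex costs much less than a wall. Walls may then contain many vortices, as in the cross-tie wall (see the survey [DKMO]). Alouges, Rivière and Serfaty [ARS] found the optimal cross-tie wall for a different model, in which entropies give sharp lower bounds. The quartic cost of weak Néel walls does not control entropy productions, and Ambrosio, De Lellis and Mantegazza [ADM] observed that supercubic line energies need not be lower semicontinuous. We treat this regime of cheap vortices.

## 2 Main results

Put $L=|\log\eta|$ and $F_{\varepsilon,\eta}=\eta L^{3/2}E_{\varepsilon,\eta}$. We assume
$$\varepsilon\le\eta\ll1,\qquad\log|\log\varepsilon|\ll|\log\eta|.\tag{2}$$

We write $m'=X^\perp$, so that $X=\nabla u$ in (1). An *entropy* is a smooth map $\Phi:S^1\to\mathbb R^2$ with $\frac{d}{d\varphi}\Phi(e^{i\varphi})=a_\Phi(e^{i\varphi})e^{i\varphi}$ for a real function $a_\Phi$. For an open set $O$, let $\mathcal A(O)$ be the set of curl-free unit vector fields $X$ for which every entropy production $\nabla\cdot\Phi(X)$ is a locally finite measure concentrated on the jump set $J$ of $X$. On $J$, define the half-angle $\theta\in(0,\frac\pi2]$ by $|X^+-X^-|=2\sin\theta$.

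**Theorem 1.** *Every sequence satisfying (2) has a subsequence $(\varepsilon_k,\eta_k)$ for which the following holds. There is a function $g$, given by the cell formula (4), such that*
$$c\sin^2\theta\le g(\theta)\le C\sin^2\theta$$
*with universal constants $c,C>0$, and $F_k=F_{\varepsilon_k,\eta_k}$ Γ-converges in $L^1(\Omega)$ to*
$$F_0(m)=\begin{cases}\displaystyle\int_Jg(\theta)\,d\mathcal H^1&\text{if (1) holds and }\nabla u\in\mathcal A(\Omega),\\+\infty&\text{otherwise.}\end{cases}$$
*More precisely:*

*(i) If $F_k(m_k)$ is bounded, then $\{m_k\}$ is relatively compact in $L^1(\Omega)$.*

*(ii) If $m_k\to m$, then $\liminf F_k(m_k)\ge F_0(m)$.*

*(iii) Every $m$ with $F_0(m)<\infty$ is the limit of a sequence with $F_k(m_k)\to F_0(m)$.*

For the three-dimensional model, let $t=2\varepsilon^2/\eta$ and $m\in H^1(\Omega\times(0,t),S^2)$, with no boundary condition. Let $\mathbf h\in L^2(\mathbb R^3)$ be the gradient field with $\nabla\cdot(\mathbf h+m\mathbf 1_{\Omega\times(0,t)})=0$, and set
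$$E^{3d}(m)=\frac1t\int_{\Omega\times(0,t)}|\nabla m|^2+\frac1{t\varepsilon^2}\int_{\mathbb R^3}|\mathbf h|^2.$$

**Theorem 2.** *If in addition $\varepsilon\ll\eta$, Theorem 1 holds for $\eta L^{3/2}E^{3d}$, with the same subsequence and the same $g$. Convergence refers to the vertical averages of the magnetizations.*

**Corollary 1.** *Along this subsequence, the accumulation points of ground states minimize $F_0$, and the minimal energy is $(\min F_0+o(1))/(\eta|\log\eta|^{3/2})$. Moreover, $0<\min F_0<\infty$ unless $\Omega$ is a disc.*

**Remark 1.** We do not compute $g$, and we do not prove that it is independent of the subsequence. Nor do we decide whether the Landau state minimizes $F_0$. By a recent preprint of Tan, Wang and Wu [TWW], the concentration requirement in the definition of $\mathcal A$ is automatic. Our proof does not use this fact.

The main point of Theorem 1 is that the two bounds match for every limit state. For comparison, the upper bounds of Conti and De Lellis [CDL] and Poliakovsky [P] for the Aviles–Giga functional assume $\nabla u\in BV$.

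The proof has three parts. First, we estimate entropy productions by the energy, using the trajectory argument of [DKO, IO1] in the presence of arbitrarily many vortices. Second, we approximate any limit state by exact solutions made of finitely many planes and cones, whose wall energy concentrates on $J$. Third, we insert almost optimal microscopic configurations into these solutions. Linear interpolation would create too much stray field, so the gluing is done by solving the eikonal equation.

Section 3 discusses the regime and Section 4 collects the tools. Section 5 proves (i) and (ii), and Sections 6 and 7 prove (iii). Theorem 2 is proved in the Appendix.

## 3 Physical context

With the diameter of the film as unit of length, $\varepsilon$ is the exchange length and $t$ is the thickness. The condition $\varepsilon\ll\eta\ll1$ reads $\varepsilon^2\ll t\ll\varepsilon$. Theorem 2 therefore covers all films with $t=\varepsilon^p$, $1<p<2$. Since no boundary condition is imposed there, it describes global minimizers of the physical energy.

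The exponent $3/2$ arises as follows. Weak walls of angle $\beta$, attached to a main wall, can change its half-angle by $\pm\beta$ on alternate intervals. Their total length is $1/\beta$ times that of the main wall, so they cost $\beta^3/(\eta L)$ per unit length of it. Repeating this on $n$ dyadic scales makes the angle perform a random walk. For $\beta\sim n^{-1/2}$, the main wall disappears on most of its length. Since $n\sim L$ scales are available, the total cost is $n\beta^3/(\eta L)\sim1/(\eta L^{3/2})$.

## 4 Some preliminaries

A unit vector field is a *zero-energy state* if all its entropy productions vanish. It is then curl-free, because $X\mapsto X^\perp$ is an entropy.

**Theorem 3** (Jabin, Otto and Perthame [JOP]). *A zero-energy state in a convex open set $O$ is either a vortex $\pm\frac{x-p}{|x-p|}$ with $p\in O$, or locally Lipschitz.*

In the second case its integral curves are straight and do not meet, so $|\nabla X|\le1/\operatorname{dist}(\cdot,\partial O)$.

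**Theorem 4** (De Lellis and Otto [DLO]). *Let $X$ be a curl-free unit vector field whose entropy productions are locally finite measures. There is a countably rectifiable set $J$ such that:*

- *$X$ has distinct strong one-sided traces $\mathcal H^1$-a.e. on $J$, and vanishing mean oscillation $\mathcal H^1$-a.e. outside $J$;*
- *the restriction of $\nabla\cdot\Phi(X)$ to $J$ is $[\Phi(X)]\cdot\nu_J\,\mathcal H^1$;*
- *$\nabla\cdot\Phi(X)$ vanishes on sets of finite length disjoint from $J$.*

We call $\mathcal W=\sin^2\theta\,\mathcal H^1\llcorner J$ the *wall measure*. Up to a rotation and a sign, a straight wall is the gradient of
$$U_\theta(x)=x_1\cos\theta+|x_2|\sin\theta.$$
Throughout, $\rho_s$ is a radial mollifier supported in $B(0,s)$.

A *configuration* in $O$ is a pair $m\in H^1(O,S^2)$, $h\in L^2(O\times(0,\infty),\mathbb R^3)$ with
$$\int h\cdot\nabla\zeta\,dx\,dz=\int\zeta(\cdot,0)\,\nabla\cdot m'\,dx\qquad\text{for all }\zeta\in C_c^\infty(O\times[0,\infty)).$$
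Its energy measure is
$$\mu=L^{3/2}\Big(\eta|\nabla m|^2+\frac\eta{\varepsilon^2}m_3^2+\int_0^\infty|h|^2dz\Big)dx.$$
By harmonic extension, every $m$ of finite energy defines a configuration in $\Omega$ with $\mu(\Omega)\le F_{\varepsilon,\eta}(m)$.

**The cell formula.** Let $Q_r=(-r,r)^2$. Define $e_k(\theta,\tau,r)$ as the infimum of $\mu(Q_r)/2r$ over configurations in $Q_r$, with parameters $(\varepsilon_k,\eta_k)$, such that
$$\frac1{|Q_r|}\int_{Q_r}|X-\nabla U_\theta|\le\tau,\qquad\mu(Q_r\cap\{|x_2|>\tau r\})\le\tau r.\tag{3}$$
We choose the subsequence so that $e_k$ converges in $[0,\infty]$ for all rational $\theta,\tau$ and all $r=2^{-j}$. If $|\theta-\theta'|\le\tau$, then $e_k(\theta',2\tau,r)\le e_k(\theta,\tau,r)$. It follows that
$$g(\theta):=\sup_{\tau>0}\liminf_{j\to\infty}\liminf_{k\to\infty}e_k(\theta,\tau,2^{-j})=\sup_{\tau>0}\liminf_{j\to\infty}\limsup_{k\to\infty}e_k(\theta,\tau,2^{-j}),\tag{4}$$
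and that $g$ is lower semicontinuous.

## 5 Proof of the compactness and of the lower bound

### 5.1 Regularization

Fix a configuration in $O$, with $\varepsilon\le\eta$ and $\eta$ small. In this section $X^0$ denotes the rotated magnetization. We put $\tilde X=\rho_\eta*X^0$ and $X=\Pi(\tilde X)$, where $\Pi$ is smooth, $|\Pi|\le1$, and $\Pi(y)=y/|y|$ for $|y|\ge\frac12$. Poincaré's inequality gives
$$\eta^2|\nabla\tilde X(x)|^2+1-|\tilde X(x)|^2\le C\int_{B(x,\eta)}\Big(|\nabla m|^2+\frac{m_3^2}{\varepsilon^2}\Big).$$
Below, $\eta\le r\le1$, and all discs on which $\mu$ is evaluated lie in $O$. We obtain
$$\int_{B(x,r)}\Big(|\nabla X|^2+\frac{1-|X|+|X-\tilde X|^2+|X-X^0|^2}{\eta^2}\Big)\le\frac{C\mu(B(x,r+\eta))}{\eta L^{3/2}},\tag{5}$$
$$\mu(B(x,2\eta))\le\eta\ \Longrightarrow\ |X|=1\text{ and }|X-X(x)|\le\tfrac1{10}\text{ in }B(x,\eta).\tag{6}$$

For $\chi$ supported in $B(x,r)$, we also have
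$$\Big|\int\chi\operatorname{curl}X\Big|^2\le\frac{C\mu(B(x,4r))}{L^{3/2}}[\chi]^2,\qquad[\chi]^2=\int_{|z|\le r}\frac{\|\chi(\cdot+z)-\chi\|_2^2}{(|z|+\eta)^3}\,dz.\tag{7}$$
Indeed, with $\chi_\eta=\rho_\eta*\chi$, the integral equals
$$\int(\chi-\chi_\eta)\operatorname{curl}X+\int\chi_\eta\operatorname{curl}(X-\tilde X)+\int(\rho_\eta*\chi_\eta)\operatorname{curl}X^0.$$
For the first two terms use (5) and $\eta^{-1}\|\chi-\chi_\eta\|_2^2+\eta\|\nabla\chi_\eta\|_2^2\le C[\chi]^2$. For the last, test $h$ with a cut-off harmonic extension of $\rho_\eta*\chi_\eta$.

Suppose that functions $\chi_i$ have disjoint supports in $B(x,r)$, with $|\chi_i|\le C$ and $\int|D\chi_i|\le P$. Then $[\sum a_i\chi_i]^2\le CLP\sum a_i^2$, and hence
$$\sum_i\Big|\int\chi_i\operatorname{curl}X\Big|^2\le\frac{CP\,\mu(B(x,4r))}{\sqrt L}.\tag{8}$$

### 5.2 Quiet discs

Let $\operatorname{osc}(x,r)$ be the minimum over $e\in S^1$ of the mean of $|X-e|$ on $B(x,r)$. Fix a large universal constant $K$. Call $B(x,r)$ *regular* if the mean of $|X-Z|$ on it is at most $K^{-6}$ for some zero-energy state $Z$. By Theorem 3, a regular disc satisfies one of the following:

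**(a)** $\operatorname{osc}(x,s)\le\frac1{10}$ for all $s\in[r/K^2,r/K]$.

**(b)** $Z$ is a vortex centered at some $p\in B(x,40r/K)$. In this case $\operatorname{osc}(\cdot,r)>\frac1{10}$ on $B(x,r/4)$, and $\operatorname{osc}(\cdot,r/K)\le\frac1{10}$ on $B(x,r/2)\setminus B(p,40r/K)$.

Let $\Lambda\le1$ be the largest number such that $B(x,r)$ is regular whenever $\mu(B(x,2r))<\Lambda r$. By (5), $\Lambda>0$. We first prove estimates in terms of $\Lambda$, and then use them to bound $\Lambda$ from below.

Given a small $\kappa>0$, call $(x,r)$ *quiet* if
$$\operatorname{osc}(x,r)\le\tfrac1{10},\qquad\mu(B(x,4r))\le\kappa\Lambda r.$$
In this case, for every $y\in B(x,r/4)$, the disc $B(y,r)$ is regular and satisfies (a).

**Lemma 1.** *There is a universal $\kappa_0>0$ with the following property. Let $\kappa\le\kappa_0$ and $0<\beta\le1$. Assume that $(x,r)$ is quiet or that $r\le K^2\eta$. Put $\mu_*=\mu(B(x,4r))$ and*
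$$\mathcal R=\beta^2r+\frac{\mu_*}{\beta\sqrt L}+r\Big(\frac{\mu_*}{\Lambda r}\Big)^{3/2},$$
*omitting the last term if $r\le K^2\eta$. Then there is a zero-energy state $\bar X$ in $B'=B(x,r/200)$ with*
$$|\nabla\bar X|\le\frac Cr,\qquad\frac12\int_{B'}|X-\bar X|^2\le\int_{B'}(1-X\cdot\bar X)\le Cr\mathcal R.\tag{9}$$
*If $\beta\ge1/L$, then for every entropy $\Phi$, extended to the unit disc as a Lipschitz map,*
$$\Big|\int\nabla\zeta\cdot\Phi(X)\Big|\le C_\Phi\mathcal R\qquad\text{for }\zeta\in C^1_c(B'),\ |\nabla\zeta|\le1/r.\tag{10}$$

**Proof.** If $r\le K^2\eta$, then (5) gives (9) with a constant $\bar X$. Otherwise, rescale lengths and $\mu$ so that $x=0$ and $r=50$, keeping the number $L$ unchanged.

**Step 1.** *Removing the vortices.* Call $y\in\bar B_{12}$ heavy if $\mu(B(y,2s))\ge\Lambda s$ for some $s\in[\eta,r]$. Apply Vitali's lemma and merge intersecting discs, as in [J, S]. This covers the heavy points by the interiors of finitely many disjoint closed discs $D_i$ with radii
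$$r_i\le10\mu(D_i)/\Lambda,\qquad\textstyle\sum r_i\le C\kappa.$$

If $y$ is not heavy, all discs $B(y,s)$ with $s\in[\eta,r]$ are regular. Iterating (a), and using (6) at the smallest scales, we see that the mean of $X$ on $B(y,s)$ is nonzero for every $s\le r/K$. At $s=r/K$, this mean is nearly constant on each $D_i$. Thus $X$ has degree zero on $\partial D_i$ for all discs meeting $\bar B_{10}$.

Consequently there is a smooth nonvanishing field on $\bar B_{10}$ equal to $X$ outside the discs $D_i$. There, $|X|=1$ by (6). By the Poincaré–Bendixson theorem, the orbits of this field leave $\bar B_{10}$ in both directions.

**Step 2.** *Orbits are almost straight.* Let $\gamma$ be an arc of an orbit, from $a$ to $b$, whose endpoints lie on the boundary of its convex hull. Let $z\in\gamma$ be farthest from $[a,b]$. This point also lies on that boundary.

Modify each of the arcs from $a$ to $z$ and from $z$ to $b$ as follows: on meeting a disc $D_i$, go straight to the last point of the arc in $D_i$. We obtain two simple paths in the convex hull. Let $P$ be their concatenation.

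For a polygonal line $\Gamma\subset\bar B_{10}$ from $a$ to $b$ with at most three segments, put $\Delta(\Gamma)=|\Gamma|-\int_\Gamma X\cdot dx$. Choose $\Gamma$ maximizing $\Delta$ under the constraint $\Delta(\Gamma)\ge2(|\Gamma|-|a-b|)$, which the chord satisfies. Define
$$H(\gamma)=\operatorname{dist}(z,[a,b])^2+\sum_{D_i\cap\gamma\ne\emptyset}r_i+\Delta(\Gamma).$$

Let $\chi$ be the winding number of $P-\Gamma$. It is universally bounded, because each of the two simple paths can be closed to a Jordan curve by going less than once around the convex hull. Green's formula gives
$$|P|-|a-b|+\tfrac12\Delta(\Gamma)\le8\sum_{D_i\cap\gamma\ne\emptyset}r_i+\Big|\int\chi\operatorname{curl}X\Big|.$$
By (8), the right side is at most $C\kappa+C\sqrt{\kappa(1+|P|)}$, so $|P|\le C$. Moreover $\operatorname{dist}(z,[a,b])^2\le C(|P|-|a-b|)$. We conclude that
$$H(\gamma)\le C\sqrt\kappa,\qquad H(\gamma)\le\frac{C\mu(T)}\Lambda+C\Big|\int\chi\operatorname{curl}X\Big|.\tag{11}$$
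Here $T$ is the $C\sqrt{H(\gamma)}$-neighborhood of $[a,b]$. It contains $\operatorname{supp}\chi$ and the discs met by $\gamma$.

Rotate so that the chord in $B_{10}$ of the orbit through $0$ is vertical and points upwards. Orbits do not cross, so the orbits through $(y,0)$, $|y|\le1$, have chords with $|dx_1/dx_2|\le1/5$.

For $1\le\varrho\le2$, let $\gamma_y^\varrho$ be the arc through $(y,0)$ up to its first exits from $\{|x_2|<\varrho\}$. By (11), it joins the two sides of this strip. All these arcs point upwards. Otherwise two nearby arcs of opposite orientations, modified as above and joined at their ends, would form a loop with circulation of order one, contradicting (8).

**Step 3.** *An integral estimate.* Put $H_\varrho(y)=\beta^2+H(\gamma_y^\varrho)$, and let $I(\varrho)$ be its upper integral over $[-1,1]$. For $\varrho<\varrho'$, let $S=\{H_{\varrho'}\le4H_\varrho\}$.

The chords of the arcs $\gamma_y^{\varrho'}$ do not cross. Hence, if $y,y'\in S$ and the tubes $T$ of $\gamma_y^\varrho$ and $\gamma_{y'}^\varrho$ meet, then
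$$|y-y'|\le\frac C{\varrho'-\varrho}\Big(\sqrt{H_\varrho(y)}+\sqrt{H_\varrho(y')}\Big).$$
Vitali's lemma gives points $y_i\in S$, with $H_i=H_\varrho(y_i)$, whose tubes are disjoint and which satisfy
$$\sum\sqrt{H_i}\le C,\qquad\int_SH_\varrho\le\frac C{\varrho'-\varrho}\sum H_i^{3/2}.$$

By (11), each $H_i$ is bounded by $C\beta^2$, by $C\mu(T_i)/\Lambda$, or by $C|\int\chi_i\operatorname{curl}X|$. In the last case use $H_i^{3/2}\le H_i^2/\beta$ and (8). The three cases yield the three terms of $\mathcal R$, so $\sum H_i^{3/2}\le C\mathcal R$. Therefore
$$I(\varrho)\le\tfrac14I(\varrho')+\frac{C\mathcal R}{\varrho'-\varrho}.$$
Iterating with $\varrho_j=2-2^{-j}$ gives $I(1)\le C\mathcal R$.

**Step 4.** *Construction of $\bar X$.* Let $p(y)$ be the slope of the chord of $\gamma_y^1$. Since these chords do not cross,
$$|p(y)-p(y')|\le|y-y'|+C\sqrt{H_1(y)}+C\sqrt{H_1(y')}.$$
Inf-convolution and truncation give a 1-Lipschitz function $\bar p$ with $|\bar p|\le\frac12$ and $|\bar p-p|\le C\sqrt{H_1}$. The segments $\{(y+s\bar p(y),s):|s|\le\frac12\}$ form a bi-Lipschitz foliation of a set containing $B'=B_{1/4}$. Let $\bar X$ be their upward unit tangent.

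Join the ends of the segment through $(y,0)$ to the ends of $\gamma_y^1$. The resulting polygonal line has length at most $|a-b|+CH_1(y)$. By the definition of $H$, it satisfies $\Delta\le CH_1(y)$. Integration in $y$ proves (9).

**Step 5.** *Entropy production.* For $|X|\le1$ and $e\in S^1$, Taylor's formula gives
$$|\Phi(X)-\Phi(e)+a_\Phi(e)(X-e)^\perp|\le C_\Phi(1-X\cdot e).$$
Take $e=\bar X$ and use $\nabla\cdot\Phi(\bar X)=0$. The gradient of $a_\Phi(\bar X)$ is parallel to $\bar X^\perp$, and $\bar X^\perp\cdot(X-\bar X)^\perp=X\cdot\bar X-1$. Hence
$$\Big|\int\nabla\zeta\cdot\Phi(X)\Big|\le\frac{C_\Phi}r\int_{B'}(1-X\cdot\bar X)+\Big|\int\zeta a_\Phi(\bar X)\operatorname{curl}X\Big|.$$
By (7), the last term is at most $C_\Phi(r\mu_*L^{-3/2})^{1/2}\le C_\Phi\mathcal R$. ∎

### 5.3 Summation over the scales

**Lemma 2.** *Let $r\ge K^2\eta$, $B=B(x,r)$ and $\mu_0=\mu(B(x,2r))$. For $|z|\le r/2$,*
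$$\int_B|X(\cdot+z)-X|\le Cr^2\Big(\frac{|z|}r\Big)^{1/4}\Big(1+\frac{\mu_0}{\Lambda r}\Big),\tag{12}$$
*and the same holds for $X^0$. For $L^{-1/2}\le\kappa\le\kappa_0$ and $\zeta\in C_c^1(B)$ with $|\nabla\zeta|\le1/r$,*
$$\Big|\int\nabla\zeta\cdot\Phi(X)\Big|\le C_\Phi\Big[\frac rL+\Big(\frac1\kappa+\frac{\sqrt\kappa}\Lambda\Big)\mu_0\Big].\tag{13}$$

**Proof.** Rescale to $r=1$ and consider the scales $s=K^{-j}\ge K\eta$, $j\ge1$. There are at most $L$ of them.

**Step 1.** *Counting.* Let $n_s$ be the least number of discs of radius $s$ covering $Z_s=\{y\in\bar B:\operatorname{osc}(y,s)>\frac1{10}\}$. Centers of irregular discs of radius $s$ can be covered by $C\mu_0/(\Lambda s)$ discs of radius $s/K$.

Every other point $y\in Z_{s/K}$ satisfies (b). Thus $y\in Z_s$, and $Z_{s/K}\cap B(y,s/2)$ lies in a disc of radius $40s/K$. It follows that
$$n_{s/K}\le C_0n_s+\frac{C\mu_0}{\Lambda s},$$
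with $C_0$ independent of $K$. We take $K\ge2C_0$. Then the points that are not quiet at scale $s=K^{-j}$ are covered by $N_s$ discs of radius $s$, where
$$sN_s\le C\Big(2^{-j}+\frac{\mu_0}{\kappa\Lambda}\Big).\tag{14}$$

**Step 2.** *Proof of (12).* We may assume that $|z|$ is small. If $|z|\le C\eta^{4/3}$, use the $L^2$ bound on the gradient. Otherwise take $s\approx|z|^{3/4}$, $\beta=s^{1/3}$ and $\kappa=\kappa_0$, and cover $B$ by discs of radius $s/400$ with bounded overlap.

By (14), those with a non-quiet center have total area at most $Cs(1+\mu_0/\Lambda)$. On the others use (9), noting that $\sum\int|X-\bar X|^2\le Cs^{2/3}(1+\mu_0/\Lambda)$. This proves (12) for $X$, and (5) transfers it to $X^0$.

**Step 3.** *A covering.* For $y\in\bar B$, let $s(y)$ be the largest quiet scale. Define a radius $r(y)$ as follows.

- If there is no quiet scale, $r(y)$ is the smallest scale.
- If $\mu(B(y,4s(y)))\le K\mu(B(y,s(y)/2000))$, then $r(y)=s(y)$.
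- Otherwise $r(y)=s(y)/K$. In this case $(y',r(y))$ is quiet for every $y'\in B(y,8r(y))$.

Select disjoint discs $B(y_i,r_i/2000)$, with $r_i=r(y_i)$, such that the discs $B(y_i,r_i/400)$ cover $\bar B$.

Within the first and the third class, intersecting discs $B(y_i,4r_i)$ have comparable radii, so they have bounded overlap. For the second class, use its defining inequality and disjointness. Together with (14), this gives
$$\sum\mu(B(y_i,4r_i))\le C\mu_0,\qquad\sum r_i\le C+\frac{CL\mu_0}{\kappa\Lambda}.$$

Order the discs by decreasing radius. Take cut-off functions $\varphi_i$ equal to $1$ on $B(y_i,r_i/400)$ and supported in $B(y_i,r_i/200)$. The functions $\psi_i=\varphi_i\prod_{l<i}(1-\varphi_l)$ form a partition of unity on $B$. They satisfy $|\nabla\psi_i|\le C/r_i$, because discs of each fixed radius have bounded overlap. Apply (10) to $\zeta\psi_i$ with $\beta=\kappa/\sqrt L$, and sum. ∎

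**Lemma 3.** *If $\eta$ is small enough, then $\Lambda\ge c$ for a universal $c>0$.*

**Proof.** Otherwise there are configurations with $\eta\to0$ and $\Lambda\to0$, and irregular discs with $\mu(B(x,2r))\le2\Lambda r$. By (5), $r/\eta\to\infty$. Rescale these discs to the unit disc. By (12) and (5), a subsequence converges in $L^1$ to a unit vector field.

By (13), its entropy productions, tested with 1-Lipschitz functions, are bounded by $C_\Phi\sqrt\kappa$ for every $\kappa\le\kappa_0$. The limit is therefore a zero-energy state. So the discs are eventually regular, a contradiction. ∎

### 5.4 Passage to the limit

**Proposition 1.** *Let $(m_k,h_k)$ be configurations in $O$ with bounded energy. Along a subsequence, $\mu_k\rightharpoonup\mu$ and $m_k\to(X^\perp,0)$ in $L^1_{loc}$, where*
$$X\in\mathcal A(O),\qquad\mu\ge g(\theta)\,\mathcal H^1\llcorner J.$$
*Moreover $g(\theta)\ge c\sin^2\theta$.*

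**Proof.** Compactness follows from (12) and Lemma 3. The limit is a curl-free unit vector field. Passing to the limit in (13), with mollifiers as test functions, gives $|\nabla\cdot\Phi(X)|\le C_\Phi\mu$. Write $\nabla\cdot\Phi(X)=f\mu$.

The set where $\mu$ has positive upper one-dimensional density has σ-finite length. By Theorem 4, it therefore suffices to show that $f=0$ at $\mu$-a.e. point $x$ of vanishing mean oscillation with $\mu(B(x,r))=o(r)$. At such a point, $(x,r)$ is quiet for small $r$ and large $k$. Taking $\beta=L^{-1/4}$ in (10), we get
$$\Big|\int\zeta f\,d\mu\Big|\le o(1)\,\mu(\bar B(x,4r))\qquad\text{as }r\to0$$
for the test functions allowed there. Almost every $x$ is a Lebesgue point of $f$ and has arbitrarily small radii with $\mu(\bar B(x,4r))\le C\mu(B(x,r/400))$. Hence $f(x)=0$, and $X\in\mathcal A(O)$.

The lower bound follows by blow-up, as in [FM]. At $\mathcal H^1$-a.e. point of $J$, the blow-up of $X$ is a straight wall. The blow-up of $\mu$ is length measure on that wall, multiplied by the density of $\mu$ with respect to $\mathcal H^1\llcorner J$. Thus (3) holds for every $\tau$, all small $r$ and all large $k$. By (4), this density is at least $g(\theta)$.

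Finally, consider configurations satisfying (3) with $\mu(Q_r)\le\alpha r$. Estimate (13) with $a_\Phi=\sin2\varphi$ gives $\theta^3\le C(\alpha+\tau)+o(1)$. This suffices when $\theta$ is bounded below.

If $\theta$, $\tau$ and $\alpha$ are small, then $(0,r/4)$ is quiet. The squared $L^2$ distance on $B(0,r/800)$ from $\nabla U_\theta$ to any $C/r$-Lipschitz field is at least $c\theta^3r^2$. Hence (9), with $\beta=L^{-1/4}$, gives $\theta^3\le C(\alpha^{3/2}+\tau)+o(1)$. In both cases $g(\theta)\ge c\sin^2\theta$. ∎

If $F_k(m_k)$ is bounded, the limit also satisfies $\nabla\cdot(m'\mathbf 1_\Omega)=0$ in $\mathbb R^2$, which gives (1). This proves (i) and (ii) of Theorem 1.

## 6 Approximation of the limit states

A *pattern of complexity $M$* is a unit vector field which is locally the gradient of a continuous selection from a list of $M$ functions of the forms
$$e\cdot x+c\quad(e\in S^1),\qquad\pm|x-p|+c.$$
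We use the same word for its potential. The jump curves of a pattern are called *walls*.

Let $u$ satisfy (1), with $X=\nabla u\in\mathcal A(\Omega)$ and $\mathcal W(\Omega)<\infty$. Let $d$ be the signed distance to $\partial\Omega$, positive inside, and extend $u$ by $d$ outside $\Omega$.

The entropy productions are finite in $\Omega$. Hence those of the extension are measures near $\bar\Omega$, bounded by $C_\Phi\mathcal H^1$ on $\partial\Omega$. By Theorem 4, the extension belongs to $\mathcal A$ near $\bar\Omega$. Moreover, at almost every boundary point, the blow-up of $u$ inside $\Omega$ is that of $d$ or of $-d$. In this section $\mathcal W$ is the wall measure of the extension.

**Proposition 2.** *There are patterns $w_\delta$ near $\bar\Omega$ converging to $u$ uniformly and in $W^{1,1}$ as $\delta\to0$, whose wall measures satisfy*
$$\limsup_{\delta\to0}\mathcal W_\delta(S)\le C\,\mathcal W(S)\qquad\text{for every compact }S\subset\bar\Omega.$$
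*For each $d_0>0$ and all small $\delta$, we also have $|w_\delta|<d$ on $\{d\ge d_0\}$.*

We need the following estimate, which also follows from [TWW, Corollary 1.1]. Our proof combines trigonometric entropies (see e.g. [GMPS]) with a telescoping argument of the kind used by Guillemin and Kazhdan [GK].

**Lemma 4.** *Let $0\le\zeta\le1$ be smooth and supported near $\bar\Omega$, and write $D^zf=f(\cdot+z)-f$. Then*
$$\limsup_{z\to0}\frac1{|z|}\|D^z(\zeta X)\|_2^2\le C\int\zeta\,d\mathcal W.$$

**Proof.** In complex notation, put $f_n=X^n/n$. For $n\ge2$, the distribution $\pi_n=\bar\partial f_{n-1}+\partial f_{n+1}$ is the production of a complex entropy with $a_\Phi=ie^{in\varphi}$. Its density on $J$ has modulus
$$\Big|\int_{-\theta}^\theta\sin(ns)\sin s\,ds\Big|\le C\min(n\theta^3,\theta/n).$$
Consequently $\sum_n|\pi_n|/n\le C\mathcal W$.

Suppose that $\bar\partial F+\partial G=\pi$, with $F,G$ bounded and compactly supported. In Fourier variables,
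$$|\hat F|^2-|\hat G|^2=|\xi|^{-2}\operatorname{Re}\Big[(\xi\hat F+\bar\xi\hat G)\,\overline{(\xi\hat F-\bar\xi\hat G)}\Big].$$
The multiplier $|e^{iz\cdot\xi}-1|^2/\xi$ corresponds to a second difference of the Cauchy kernel, whose $L^1$ norm is $C|z|$. Hence
$$\|D^zF\|_2^2-\|D^zG\|_2^2\le C|z|\,|\pi|(\mathbb R^2)\,(\|F\|_\infty+\|G\|_\infty).$$

Take $F=\zeta f_{n-1}$ and $G=\zeta f_{n+1}$, divide by $|z|$, and sum over even $n$. The terms $\zeta\pi_n$ give the desired bound. The terms containing $\nabla\zeta$ are bounded by $C_\zeta/n^2$. Each of them tends to zero with $z$, because $|e^{iz\cdot\xi}-1|^2/(|z||\xi|)$ is bounded and tends to zero pointwise. ∎

**Proof of Proposition 2.** Put $\sigma=\delta^{5/4}$ and
$$v=(1-\sigma)\rho_\delta*u,\qquad q=1-|\nabla v|^2+\delta^2|\nabla^2v|^2.$$
Then $q\ge\sigma$, and $q$ is bounded by $C\sigma$ plus $C$ times the mean of $|D^zX|^2$ over $|z|\le\delta$. By Lemma 4,
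$$\limsup_{\delta\to0}\frac1\delta\int\zeta^2q\le C\int\zeta\,d\mathcal W.\tag{15}$$

**Step 1.** *Adapted rectangles.* The function
$$D(x,R)=2R-\max_{a,b\in\bar B(x,R)}(v(b)-v(a))$$
is nondecreasing in $R$ and lies between $2\sigma R$ and $2R$. Define $R=R(x)$ by $R\,D(x,R)=\delta^2$, and put
$$H=\delta^2/R,\qquad\omega=\delta/R.$$
Then $\delta/2\le R\le\delta^{3/8}$. Let $e=e(x)$ be the direction of $b-a$ for a maximizing pair.

The point $x$ lies within $C\delta$ of $[a,b]$, and $v(b)-|y-b|\le v(y)\le v(a)+|y-a|$. Therefore
$$|v(y)-v(x)-e\cdot(y-x)|\le C\,\frac{\delta^2+((y-x)\cdot e^\perp)^2}R\qquad\text{for }|y-x|\le R/2.\tag{16}$$
Define
$$Q_A(x)=\{y:|(y-x)\cdot e|\le R/4,\ |(y-x)\cdot e^\perp|\le A\delta\}.$$

We shall use the following *direction test*. Consider a segment of length at least $cR$ ending at $y\in Q_A(x)$, along which $v$ increases by at least its length minus $CH$. Then its direction differs from $e$ by $O(\omega)$. To see this, keep its last portion of length $c'R$, prolong it by $[y,y+c'Re]$, and use (16) and the Lipschitz bound on $v$.

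For $y\in Q_A(x)$, we have
$$C_A^{-1}R(x)\le R(y)\le C_AR(x),\qquad|e(y)-e(x)|\le C_A\omega(x).\tag{17}$$
Indeed, (16) gives $D(y,R/8)\le C_AH$, hence the lower bound on $R(y)$. The direction test gives the last inequality. If $R(y)$ is much larger than $R(x)$, then $x\in Q_{A'}(y)$, and we exchange the two points. The test and the first two assertions are trivial when $A\delta\ge R/8$.

Choose a maximal family of points $p$ such that the rectangles $Q_1(p)$, shrunk by a small universal factor, are disjoint. By (17), the rectangles $Q_1(p)$ cover the plane, and the rectangles $Q_A(p)$ have bounded overlap. Also, every $x$ has a point $p$ with
$$R/16\le(x-p)\cdot e\le R/4,\qquad|(x-p)\cdot e^\perp|\le\delta.\tag{18}$$

**Step 2.** *Definition of $w_\delta$.* For large universal constants $C_1$ and $N$, let
$$\phi_p(x)=\min_{0\le s\le R(p)/8}\Big\{v(p)+C_1H(p)-(1-N\omega(p)^2)s+|x-p+se(p)|\Big\}.$$
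This is a convex pattern, made of at most two planes and two cones. We call $y=p-se(p)$ a *source*. By (16), the expression in braces is at least $v(y)+N\omega(p)^2s+|x-y|$.

Set $w=w_\delta=\min_p\phi_p$. Using (18) and $s=0$, we obtain
$$v\le w\le v+C_2H,\tag{19}$$
with $C_2$ independent of $N$. Since $v$ is $(1-\sigma)$-Lipschitz, the minimum is locally finite. Thus $w$ is a pattern and converges uniformly to $u$. The gradients converge strongly because they all have unit length.

Suppose that a source $y$ realizes the minimum at $x$. Then
$$|x-y|-(v(x)-v(y))+N\omega(p)^2s\le C_2H(x).\tag{20}$$
Fix a small universal $c_1$. If $|x-y|\ge c_1R(x)$, we call the source far, and the direction test applies.

Otherwise (16) and (20) give $y\in Q_A(x)$, with $A$ independent of $N$. By (17), the quantities at $p$ and $x$ are then comparable. For large $N$, (20) excludes $s=R(p)/8$. Minimality in $s$ therefore gives $e(p)\cdot\frac{x-y}{|x-y|}\ge1-N\omega(p)^2$. In both cases,
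$$|\nabla w-e|\le C\omega\quad\text{a.e.}\tag{21}$$

**Step 3.** *Walls in one rectangle.* Let $Q=Q_1(x)$. Where a far source realizes the minimum, the second derivatives of $w$ are bounded above by $C/R$. Only boundedly many functions $\phi_p$ contribute through the other sources, and they are convex.

By (21), the derivative of $w$ along any segment of $Q$ in direction $e^\perp$ thus has total variation at most $C\omega$. When $\omega$ is small, all walls in $Q$ are almost parallel to $e$ and have angle $O(\omega)$. Hence
$$\mathcal W_\delta(Q)\le C\omega^2R\le\frac C\delta\int_Q\omega^2.\tag{22}$$
When $\omega$ is not small, $R$ is comparable to $\delta$, and slicing in both directions gives the same bound.

**Step 4.** *Estimate of $\omega$.* Along each flow line of $\nabla v$, let $\Theta_+$ be the solution of $\delta\dot\Theta_+=q-\Theta_+^2$ that stays in $[\sqrt\sigma,C]$ for all times. Define $\Theta_-$ in the same way for the reversed flow.

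Since $\frac d{dt}(\delta/\Theta_+)\le1$, we have $\Theta_+\le2\Theta_+(x)$ during the time $\delta/(2\Theta_+(x))$ before the flow line reaches $x$. The integral of $q$ over this time is thus at most $3\delta\Theta_+(x)$. With $T=\delta/(3\Theta_+(x)+3\Theta_-(x))$, it follows that
$$D(x,T)\le\int_{-T}^Tq\,dt\le\delta^2/T.$$
Hence $R\ge T$, that is, $\omega\le3(\Theta_++\Theta_-)$.

Integrating the equation for $\Theta_\pm$ by parts, we find
$$\int\zeta^2\Theta_\pm^2\le\int\zeta^2q+C\int\zeta^2\Theta_\pm\sqrt q+2\delta\int\zeta\Theta_\pm|\nabla\zeta|.$$
So $\int\zeta^2\omega^2\le C\int\zeta^2q+C\delta^2\int|\nabla\zeta|^2$. Together with (15) and (22), this proves the estimate on $\mathcal W_\delta$.

**Step 5.** *The inequality $|w|<d$.* We may assume that $d$ is $C^{1,1}$ on $\{|d|\le2d_0\}$. By the Lipschitz bound, it suffices to consider a point $x$ with $d(x)=d_0$. On the normal segment from the level $d_0/2$ to $x$, we have $|v|\le d-\sigma d_0/4$, and $d-v$ is nondecreasing. Thus $w(x)>-d(x)$ by (19).

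If $(d-v)(x)>2C_2\delta$, then (19) also gives $w(x)<d(x)$. Otherwise some subsegment of length $2T$, with $T=c\sqrt{\delta d_0}$, carries an increase of $d-v$ of at most $C\delta T/d_0\le\delta^2/T$. At its midpoint, $H\le\delta^2/T\ll\sigma$. So $w<d$ there, and hence also at $x$. ∎

## 7 Upper bound

### 7.1 Three constructions

The first lemma makes the discussion of Section 3 precise. Its use of a stopped martingale with small steps is modelled on a construction of Kahane [K].

**Lemma 5.** *Let $I$ be an interval of the $x_1$-axis and let $n$ be a large integer. One can modify $U_\theta$ within distance $C\sqrt n\,|I|$ of $I$ to obtain a piecewise affine pattern of complexity $C2^n$. Its walls on $I$ and its new walls satisfy*
$$\int\sin^4\theta'\,d\mathcal H^1\le Cn^{-1/2}|I|\sin^2\theta,$$
*where $\theta'$ is their half-angle. The modifications for disjoint intervals do not overlap.*

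**Proof.** We work in the upper half-plane, reflect evenly, and allow $\theta\in(0,\pi)$.

**Step 1.** *One subdivision.* Let $\beta\ll\sin\theta$, and let $x_I$ be the midpoint of $I$. Use the coordinates
$$x=x_I+\frac{|I|}2\Big(\xi e_1+s\frac{\sin\theta}\beta e^{i\theta}\Big).$$
Let $T(I,\theta,\beta)$ be the triangle with base $I$ and apex $(\xi,s)=(0,\frac34)$.

Let $l_0=U_\theta$ in the upper half-plane. Let $l_p$ be the affine function with gradient $e^{i(\theta-p\beta)}$ that agrees with $l_0$ at the left end of $I$ for $p=1,3$, and at the right end for $p=-1,-3$. Then
$$l_p-l_0=\tfrac12|I|\beta\sin\theta\,\Big(|p|+p\xi-\frac{p^2s}2+O(\beta/\sin\theta)\Big).$$
Replace $l_0$ by $\max(l_0,\min(l_1,l_3,l_{-1},l_{-3}))$.

In the limit $\beta/\sin\theta\to0$, the change takes place in the triangle with base $I$ and apex $(0,\frac23)$. The new function equals $l_{\pm1}$ on the triangles with vertices $(\mp1,0)$, $(0,0)$, $(0,\frac12)$. Call their bases $I_\pm$. The triangles $T(I_\pm,\theta\mp\beta,\beta)$ have apexes tending to $(\mp\frac18,\frac38)$, which are interior points of these faces.

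Consequently the modification stays in $T(I,\theta,\beta)$, and can be repeated in each of the two faces with any slightly larger $\beta$. The new walls have angle $O(\beta)$ and length at most $C|I|\sin\theta/\beta$. They contribute at most $C\beta^3|I|\sin\theta$ to the integral. The mean of $\cos\theta$ over $I$ is preserved exactly.

**Step 2.** *Iteration.* At step $j\le n-n^{3/4}$, use $\beta_j=A/\sqrt{n-j}$ on every *active* interval $I'$, meaning one with $\sin^2\theta_{I'}>n^{-1/2}$. On these intervals $\beta_j\ll\sin\theta_{I'}$.

Let $\Psi''(c)=-(1-c^2)^{-1/2}$ and $\Psi(\pm1)=0$. Then $\Psi$ is comparable to $1-c^2$. Put $Z_j=\sum_{\rm active}|I'|\Psi(\cos\theta_{I'})$. By concavity,
$$Z_j-Z_{j+1}\ge c\beta_j^2\sum_{\rm active}|I'|\sin\theta_{I'}\ge c'\beta_j^2Z_j.$$
For a large universal $A$, this gives $Z_j\le Z_0(1-j/n)^2$. After summation by parts, the new walls contribute at most
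$$C\sum_j\beta_j(Z_j-Z_{j+1})\le CZ_0n^{-1/2}.$$

The intervals still active at the end contribute at most $CZ_0n^{-1/2}$. The others contribute at most $n^{-1/2}\sum|I'|\sin^2\theta_{I'}\le n^{-1/2}|I|\sin^2\theta$, by concavity of $1-c^2$. ∎

The next lemma separates the walls of a pattern.

**Lemma 6.** *Let $X$ be a pattern of complexity $M\ge2$ in a bounded region, and let $\ell\le M^{-C}$. There is a square grid of side $\ell$ with the following property. In each square $Q$ that meets a wall or lies within $\ell$ of the vertex of a cone, $X$ can be replaced by a field $X'$ that is either constant or of the form $e\cos\theta\pm e^\perp\sin\theta$. In the second case its walls are parallel to $e$ and at least $\ell^{5/4}$ apart. Moreover:*

*(i) We have*
$$\sum_Q\Big(\int_{\partial Q}|X'-X|+\mathcal H^1(\partial Q\cap N_Q)\Big)\le M^C\ell^{1/8},$$
*where $N_Q$ is the $\ell^{5/4}$-neighborhood of the lines carrying the new walls of $Q$.*

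*(ii) For $p=2,4$, the sum of $\ell\sin^p\theta$ over the new walls is at most $C\int_J\sin^p\theta\,d\mathcal H^1+M^C\ell^{1/8}$.*

*(iii) The edges of the modified squares have length at most $M^Cs$ in any disc of radius $s$.*

*It suffices that $X$ be a pattern within distance $\sqrt\ell$ of each of these squares, except for squares within $2\sqrt\ell$ of $CM$ prescribed points.*

**Proof.** The walls lie on at most $CM^2$ straight or convex conic arcs. Mark their endpoints and isolated intersections, the vertices of the cones, and the prescribed points. There are at most $M^C$ marked points. Convexity gives (iii).

Call a square good if it is farther than $2\sqrt\ell$ from the marked points and every wall meeting it has two properties. Its direction varies by at most $\ell^{1/4}$ over a length $\sqrt\ell/2$ on either side, and it makes an angle of at least $\ell^{1/8}$ with the grid.

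Each arc has bounded length and total curvature. After averaging over the orientation of the grid, there are therefore at most $M^C\ell^{-7/8}$ bad squares. In these, take $X'$ constant.

The walls meeting a good square do not cross, so they are parallel to one direction $e$ up to $C\ell^{1/4}$. Tangential components do not jump, and $|\nabla X|\le\ell^{-1/2}$ between walls. Thus, for some $\theta\in[0,\frac\pi2]$, the field $X$ is within $CM\ell^{1/8}$ of $e\cos\theta\pm e^\perp\sin\theta$ in $Q$.

If $\sin\theta\le C'M\ell^{1/8}$, take $X'=e$. Otherwise move each wall by $O(\ell^{5/4})$ to a line $x\cdot e^\perp\in\ell^{5/4}\mathbb Z$, and cancel coinciding walls in pairs. Each move affects a length $O(\ell^{9/8})$ of $\partial Q$, which gives (i). Each new wall corresponds to a distinct old wall of length $\ell$ in $3Q$ with almost the same angle, which gives (ii). ∎

The last lemma extends the trace of a microscopic configuration by an exact solution. For a closed rectangle $R$, put
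$$V_\infty(x)=\min_{p\in R}(U_\theta(p)+|x-p|).$$
This function is convex, and locally semiconcave outside $R$. Hence it is $C^1$ there. Also $V_\infty\ge U_\theta$, with equality exactly at the points whose backward characteristic meets $R$.

**Lemma 7.** *Let $f$ be a piecewise affine, 1-Lipschitz, possibly multivalued function of arc length on $\partial R$, with $\|f'(\cdot+s)-f'\|_{L^1}\le As^{1/8}$ for all $s>0$. Outside $R$, define*
$$V(x)=\min\{f(p)+|x-p|:p\in\partial R\text{ visible from }x\},$$
*using a continuous branch of $f$. Then $\nabla V$ is a pattern and $V=f$ on $\partial R$. If $f\to U_\theta$ in $W^{1,1}$ with $A$ fixed, then on bounded sets $V\to V_\infty$ uniformly and in $W^{1,1}$, and the wall measure of $V$ tends to zero. This is uniform for $R$ in a compact family.*

**Proof.** Minimizing over one affine piece of $f$ produces planes and cones. We may also allow paths that bend around a corner of $R$, without changing the minimum. Thus $V$ is semiconcave with constant $1/\operatorname{dist}(\cdot,R)$.

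Uniform convergence is clear. Since $V_\infty$ is $C^1$, the gradients converge uniformly away from $R$, and their total variation stays bounded there. So the wall measure tends to zero away from $R$. It remains to bound it near $R$.

A Whitney square of size $y$ has wall measure at most $Cy$. Put $N=y^{-1/17}$, and suppose that the square lies over a side, farther than $2Ny$ from the corners. Let $I$ be the interval of length $2Ny$ centered below it, let $c$ be the mean of $f'$ on $I$, and put $\epsilon=y^{-1}\int_I|f'-c|$.

Because $f$ is 1-Lipschitz, restricting the minimum to $I$ changes it by $O(y/N)$. Hence $V$ is within $Cy(\epsilon+1/N)$ of an affine function on the doubled square. By semiconcavity, the oscillation of $\nabla V$ on the square is at most $C(\epsilon+1/N)^{1/2}$. Its wall measure is therefore at most $Cy(\epsilon+1/N)^{1/2}$.

The average of $\epsilon$ over the squares of size $y$ is at most $CAN(Ny)^{1/8}=CAy^{1/17}$. Their total wall measure is thus at most $C_Ay^{1/34}$, which is summable over dyadic $y$. ∎

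### 7.2 Proof of Theorem 1 (iii)

We use the lengths
$$\gamma=\eta^a,\qquad\ell_1=\gamma^{C_*},\qquad\ell_2=\ell_1^{C_*}=\eta^{1/10},\qquad\lambda=\eta L^{-2},$$
where $C_*$ is a large universal constant and $a=1/(10C_*^2)$. A quantity is *negligible* if it is $O(\eta^c)$ for some $c>0$. By (2), it stays negligible after multiplication by powers of $L$ and $|\log\varepsilon|$.

During the construction we allow *faults*. These are curves across which the field jumps with no compatibility condition. Their *mass* is the integral of the size of the jump.

Steps 5–7 below replace the walls of a pattern at a cost bounded by a universal multiple of their wall measure. These steps make no use of $g$. Applied to $\nabla U_\theta$ in $Q_2$, with test functions supported over $Q_1$, they give configurations converging to $\nabla U_\theta$ with $\limsup\mu_k(Q_1)\le C\sin^2\theta$. By Proposition 1,
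$$g(\theta)\le C\sin^2\theta.$$

Now let $F_0(m)<\infty$ and fix a small $\alpha>0$. Put $\mathcal W^*=\mathcal W\llcorner\Omega+\mathcal H^1\llcorner\partial\Omega$.

**Step 1.** *Choice of discs.* At $\mathcal W^*$-a.e. point, the blow-up of $u$ is, up to a rotation and a sign, $U=U_\theta$ in the interior, or $U=x_2$ on $\{x_2>0\}$ at the boundary. In the second case put $\theta=\pi/2$.

For each such point, choose small numbers $b$, $\sigma$, $\tau$ in this order, each depending on $\alpha$, $\theta$ and the preceding ones. Put $b'=b^{1/4}$. By (4), for interior points there are arbitrarily small radii $r$ with
$$\limsup_ke_k(\theta,\tau,r)<g(\theta)+\alpha\sin^2\theta.\tag{23}$$

The Besicovitch covering theorem gives finitely many disjoint discs $D$, of radius $2r$, that cover $\mathcal W^*$ up to $\alpha$. We take them so small that their total area is less than $\alpha$, and that in each of them $u$ and $\mathcal W^*$ are as close to their blow-ups as we wish. We may also assume
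$$\sum_{\rm interior}4r\,g(\theta)\le F_0(m)+\alpha.\tag{24}$$

Choosing the interior discs first, we arrange that they lie in $\{d>2d_1\}$ and that the boundary discs lie in $\{|d|<d_1/2\}$. Here $d_1<\alpha$, and $d$ is $C^{1,1}$ on $\{|d|\le4d_1\}$. Let $d_0$ be smaller than all the numbers $br$. Take $w=w_\delta$ from Proposition 2, with $\delta$ small.

In each disc we measure lengths in units of $r$, and we subtract the value of $u$ at the center.

**Step 2.** *Opening a window in each disc.* Let $p=(\cos\theta,\sin\theta-\sigma)$ and
$$\phi^+(x)=p\cdot x+3\sigma b+\sqrt{1-|p|^2}\,\operatorname{dist}(x\cdot p^\perp/|p|,\,l\mathbb Z).$$
Choose $l$ so that the last term has maximum $\sigma b/10$. Put $\phi^-(x)=\phi^+(x_1,-x_2)$ and $\phi(x)=\phi^+(x_1,|x_2|)$. Then $\phi$ is a pattern and
$$0\le\phi-U-\sigma(3b-|x_2|)\le\sigma b/10,\qquad|\nabla\phi-\nabla U|\le C\sqrt\sigma.$$
In boundary discs we use $\phi=\phi^+$ and work only near $\bar\Omega$. Define
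$$W=\{|x_1|<2-b'/2,\ |x_2|<5b/2\},\qquad\Sigma=\{|x_1|\le2-b'/8,\ |x_2|\le4b\}\subset D.$$

With $x_*=2-b'/4$, let $\phi_c$ be the minimum of $\phi$ and the two planes $U(\pm x_*,0)+x_*\mp x_1$. Then $\phi_c=\phi\ge U+\sigma b/2$ on $W$, and $\phi_c\le U-\sigma b/2$ on $\partial\Sigma$. Apart from the central wall in $W$, the wall measure of $\phi_c$ in $\Sigma$ is at most $C_\theta(\sqrt\sigma+b')$.

Replace $w$ in $\Sigma$ by $\max(w,\phi_c-s)$, with $0\le s\le\sigma b/4$. This equals $\phi-s$ on $W$ and $w$ near $\partial\Sigma$. By the coarea formula, we can choose $s$ so that the wall measure on $\{w=\phi_c-s\}$ is at most
$$\frac C{\sigma b}\int_{\Sigma\cap\{|w-\phi_c|\le\sigma b\}}|\nabla w-\nabla\phi_c|^3\le C_\theta(\sqrt\sigma+b).$$
Here we used that $w$ is close to $U$, and that the two planes occupy an area $O(\sigma b^2)$ of the domain of integration.

By Proposition 2, the total wall measure in $\bar\Omega$ is now $O(\alpha)$, apart from the central walls of the interior windows.

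**Step 3.** *The boundary condition.* Let $P$ be a $\gamma$-net of $\{d=-d_1\}$ and put $d_k=\operatorname{dist}(\cdot,P)-d_1+\gamma$. On $\{-\gamma\le d\le d_1\}$, this is a uniformly semiconcave pattern with
$$d+\gamma\le d_k\le d+2\gamma,\qquad|\nabla d_k-\nabla d|\le C\gamma.$$
Its wall measure is therefore $O(\gamma)$.

Choose a small $s_0$ such that $|w_\delta|\le d-3s_0$ on $\{d\ge d_0\}$. For $s\in[0,s_0]$, replace $w+s$ on $\{-\gamma/2<d<d_1\}$ by
$$\max(-d_k,\min(w+s,d_k)).$$
The average over $s$ of the wall measure on $\{|w+s|=d_k\}$ is at most
$$\frac C{s_0}\sum_\pm\int_{\{0<d<d_1,\ |d\mp w|\le2s_0\}}|\nabla d\mp\nabla w|^3+o(1).$$

On each normal to $\partial\Omega$, the quantity $|\nabla d\mp\nabla w|^2$ is twice the derivative of the monotone function $d\mp w$. Each normal therefore contributes at most $C$. A normal starting in a window with $|x_1|\le2-b'$ contributes at most $C\sqrt\sigma$, since it meets the domain of integration only where $w$ comes from $\phi$. The remaining normals start in a set of length $O(\alpha)$. The new wall measure is thus $O(\alpha)$.

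By the same averaging, we may assume that $w+s$ has boundedly many zeros on $\partial\Omega$, and that $\{|w+s|\le C\gamma\}\cap\partial\Omega$ has length $O(\gamma)$.

On $\partial\Omega$, let $\psi_0=0$ where $w+s>0$ and $\psi_0=\pi$ elsewhere. In $\{0<d<5\lambda\}$, use the field $e^{i\psi}\nabla d$. Here $\psi(x)$ is the mean of $\psi_0$ over the arc of length $2d(x)$ centered at the projection of $x$. Near each zero, turn this field out of the plane in a core of radius $\min(\varepsilon,\lambda)$.

This layer satisfies the boundary condition. Its exchange and $m_3$ energies are $O(|\log\varepsilon|)$. The curve $\{d=5\lambda\}$ is a fault of negligible mass.

**Step 4.** *Insertion of almost optimal configurations.* Fix an interior disc, and take configurations in $Q_1$ realizing (23). Let
$$R=y+[-1+b',1-b']\times[-b,b],\qquad|y_1|\le b'/10,\quad|y_2|\le b/10.$$
By (3), (12) and Fubini's theorem, we can choose $y=y_k$ such that:

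- $\int_{\partial R}(|\nabla m|^2+\varepsilon^{-2}m_3^2)=O(\eta^{-1}L^{-3/2})$;
- $\int_{\partial R}|X-\nabla U|\le C_b\tau$, and translation by $s$ along a side changes $X$ by at most $C_bs^{1/8}$ in $L^1$;
- the integral of $L^{3/2}|h|^2$ is at most $C/b'$ on the vertical faces over the short sides, and at most $C\tau/b$ on those over the long sides.

The first property and $\varepsilon\le\eta$ imply that $m_3\to0$ uniformly on $\partial R$. Extend $m$ to distance $5\lambda$ from $R$ along rays from its center, bringing its latitude linearly to zero within distance $\lambda$. The exchange and $m_3$ energies of this layer are $O((\lambda+\varepsilon^2/\lambda)/\eta)=O(L^2)$.

Divide $\partial R$ into intervals of length about $\gamma$. Surround $R$ by a collar of width $\gamma$, forming a rectangle $R'$. Outside the layer, fill the part of the collar over each interval with the unit vector closest to $X$ in $L^1$ on that interval. In the four corners use an adjacent value. This creates faults of mass $O(\gamma^{1/8})$.

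Let $f'$ be the tangential component of the collar field on $\partial R'$, and let $V$ be given by Lemma 7. Its period $q=\oint f'$ is $O(C_b\tau)$. A wall occurs on $\partial R'$ only where the collar field points inwards. This set has length at most $Cb+C_{b,\theta}\tau+o(1)$.

To cancel the period, we use two copies. Translate $R'$ by $-e_1$, and translate its mirror image in the $x_1$-axis by $e_1$. The reflection preserves $U$ and reverses the sign of the curl. Denote the corresponding exterior solutions by $V_1,V_2$, normalized to be close to $U$ on the rectangles. Their periods are $q$ and $-q$.

Between the rectangles, move the central wall of $\phi$ to the polygonal line $\{\phi^--\phi^+=q\}$, using $\phi^+$ above it and $\phi^-$ below it. Cut $V_1$ and $V_2$ along this line. All three functions then have the same constant jump across it, so their minima have well-defined curl-free gradients.

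In the half of $W$ containing the $i$-th rectangle, replace $\phi$ by
$$\min(\phi,V_i+s),\qquad\sigma b\le s\le3\sigma b/2.$$
For small $\tau$, this equals $V_i+s$ near the rectangle. It equals $\phi$ near the boundary of the half-window. Indeed, $\phi-U\le0.6\,\sigma b$ on the horizontal sides, while $V_\infty-U$ has a positive lower bound, independent of $\sigma$, on the vertical sides.

By the coarea formula and Lemma 7, we can choose $s$ so that the wall measure on $\{\phi=V_i+s\}$ is at most
$$C\sqrt\sigma+\frac C{\sigma b}\int_{\{V_\infty-U\le3\sigma b\}}|\nabla V_\infty-\nabla U|^2+o(1).$$
The integral is over the half-window, and $o(1)\to0$ as $k\to\infty$ and then $\tau\to0$.

Along a characteristic of $U$, the integrand is $-2$ times the derivative of $V_\infty-U$. Each characteristic thus contributes at most $6\sigma b$ to the integral. Only those within $Cb'$ of the vertical sides contribute at all. The bound is therefore $C_\theta(\sqrt\sigma+b')+o(1)$.

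Outside the inserted rectangles and the thin layers, we now have a pattern of complexity $O(1/\gamma)$, interrupted by faults of negligible mass. Its total wall measure is $O(\alpha)$.

**Step 5.** *Replacement of the remaining walls.* Apply Lemma 6 with $\ell=\ell_1$, prescribing the points where the collar faults reach the boundaries $\partial R'$.

In each modified square $Q$, extend the parallel walls to $3Q$ and divide them into intervals of length $\ell_1^2$. Apply Lemma 5 to each interval with $2^n\approx1/\ell_1$, so that $n\ge cL$. The modifications stay well within the separation $\ell_1^{5/4}$. They produce a pattern of complexity at most $\ell_1^{-3}$ near $Q$. Apply Lemma 6 to it with $\ell=\ell_2$, and restrict the result to $Q$.

The final walls satisfy
$$\sum\ell_2\sin^4\theta\le O(\alpha)L^{-1/2}.\tag{25}$$
Replace each of them, inside its square, by a Néel profile. Let $s$ be the signed distance to its line, let $T=\ell_2^{5/4}/2$, and set
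$$X\cdot e=\cos\theta+(1-\cos\theta)\psi(s),\qquad\psi(s)=\Big(1-\frac{\log(1+s^2/\eta)}{\log(1+T^2/\eta)}\Big)_+.$$
Keep the sign of $X\cdot e^\perp$ and the constraint $|X|=1$. Direct computation, using the radial extension of $\psi$ for the second bound, gives
$$\int\frac{\psi'^2}{1-\psi}\le C\eta^{-1/2},\qquad\|\psi\|^2_{\dot H^{1/2}(\mathbb R)}\le\frac CL,\qquad\int\psi^2\le\frac{CT}{L^2}.$$

Call the resulting field $Y$. It jumps only across faults. Outside the inserted rectangles, its piecewise Dirichlet energy is $O(\eta^{-3/5})$.

The faults form three families: those of Steps 3 and 4, the edges from the first grid, and the edges from the second grid. They have length at most $As$ in discs of radius $s$, with the following bounds:

| Family | $A$ | Mass |
|---|---|---|
| Steps 3 and 4 | $O(1)$ | $O(\gamma^{1/8})$ |
| First grid | $\gamma^{-C}$ | $\gamma^{-C}\ell_1^{1/8}$ |
| Second grid | $\ell_1^{-C}$ | $\ell_1^{-C}\ell_2^{1/8}$ |

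For the grids, these bounds follow from Lemma 6, because all later changes occur in the sets $N_Q$. The modified squares meet the first family in a length $O(\gamma)$. Indeed, they meet it only near prescribed points or vertices of cones, near the walls of $d_k$ (which are transversal to it), and near the exceptional boundary set of Step 3. In each family, $A$ times the mass is negligible.

**Step 6.** *Removal of the faults.* Let $\zeta$ equal $1$ within distance $\lambda$ of the faults and $0$ beyond distance $2\lambda$, with $|\nabla\zeta|\le C/\lambda$. Put $Y_1=\zeta\,\rho_\lambda*Y+(1-\zeta)Y$. Near the faults, $Y$ takes values in $S^1$, and
$$\int_{\{\zeta>0\}}\big(|\nabla Y_1|^2+\lambda^{-2}|Y_1-Y|^2\big)\le C\big(\lambda^{-1}\,\text{mass}+\eta^{-3/5}\big)\le\eta^{-1+c}.$$

We use the projection argument of Hardt, Kinderlehrer and Lin [HKL]. For $|p|\le\frac14$, let $\Pi_p$ retract $\bar B_1\setminus B(p,\varepsilon)$ radially from $p$ onto the equator $S^1$. Extend it to map $B(p,\varepsilon)$ onto a hemisphere, with Lipschitz constant $C/\varepsilon$. Replace $Y_1$ by $\Pi_p(Y_1)$ on $\{\zeta>0\}$.

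Averaging over $p$, we find a choice for which the exchange and $m_3$ energies there are at most $C|\log\varepsilon|\eta^{-1+c}$. Moreover $|\Pi_p(Y_1)-Y|\le C|Y_1-Y|$.

After rotation by $\pi/2$, this defines an admissible magnetization $m_k$. Let $X_k$ be its rotated in-plane part. Outside the inserted rectangles, the first two terms of the energy contribute $o(1)$ to $F_k(m_k)$.

**Step 7.** *The stray field.* In Fourier variables one sees that
$$\|\operatorname{curl}X_k\|_{\dot H^{-1/2}}\le\|\rho_\lambda*\operatorname{curl}Y\|_{\dot H^{-1/2}}+C\lambda^{-1/2}\|X_k-Y\|_2+C\lambda^{1/2}\|\operatorname{curl}X_k\|_2.$$
Here and below, $Y$ stands for its in-plane part. The last two terms are $o(L^{-3/4})$. We split $\operatorname{curl}Y$ into four contributions.

*Néel profiles.* Let $B$ be the sum of the fields $(1-\cos\theta)\psi\,e$, each restricted to the region where it is used. Up to charges on the faults, the profiles contribute $\operatorname{curl}B$. The summands have disjoint supports, so the difference-quotient formula for the $\dot H^{1/2}$ norm gives
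$$\|\rho_\lambda*B\|_{\dot H^{1/2}}^2\le\frac CL\sum\ell_2\sin^4\theta+\text{negligible}\le O(\alpha)L^{-3/2}$$
by (25). The negligible term comes from the ends of the profiles. It is bounded by $CL$ times the lengths in Lemma 6(i).

*Faults.* The charge $\pi$ on each family, including the jumps of $B$, has bounded density and obeys the bounds in the table. Thus
$$\|\rho_\lambda*\pi\|^2_{\dot H^{-1/2}}\le C\iint\frac{d|\pi|\,d|\pi|}{|x-y|+\lambda}\le CAL\,|\pi|(\mathbb R^2),$$
which is negligible.

*Thin layers.* These have area $O(\lambda)$ and Dirichlet energy $O(L^2+|\log\varepsilon|)$. Their contribution is negligible, because $L^{4/3}\subset\dot H^{-1/2}$.

*Inserted rectangles.* Let $\zeta$ be a test function on the upper half-space. In units of $r$, for each rectangle,
$$\int_R\zeta\,\nabla\cdot m'=\int_{R\times(0,1)}h\cdot\nabla((1-z)\zeta)-\int_{\partial R\times(0,1)}(1-z)\zeta\,h\cdot\nu_R.$$
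The two rectangles in $D$ carry opposite total charges. We may therefore subtract from $\zeta$ its mean on $D\times(0,1)$.

Use the Sobolev inequality in $L^6$, the trace inequality in $L^4$, and the third property in Step 4. The charge of the pair, applied to $\zeta$, is at most
$$\Big(\sqrt2\,\|h\|_2+CL^{-3/4}\big(b^{1/8}+\sqrt{\tau/b}\big)\Big)\|\nabla\zeta\|_{L^2(D\times(0,1))}.$$
The cylinders over the discs are disjoint, so these bounds add in squares.

Combining the four contributions with Step 6, (23) and (24), we obtain
$$\limsup_kF_k(m_k)\le\sum_{\rm interior}4r\,(g(\theta)+\alpha\sin^2\theta)+O(\sqrt\alpha)\le F_0(m)+O(\sqrt\alpha).$$
Also $\limsup_k\|m_k-m\|_{L^1}=O(\alpha)$. A diagonal argument completes the proof of Theorem 1. ∎

**Proof of Corollary 1.** The convergence statements follow from (i)–(iii). The Landau state has a $BV$ gradient, so it has finite energy $F_0$ by the chain rule.

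If $F_0(m)=0$, then $\nabla u$ is a zero-energy state. An interior extremum $p$ of $u$ must be a vortex. By Theorem 3, $u=u(p)\pm|x-p|$ on every segment from $p$ up to the first boundary point. Since $u=0$ there, $\Omega$ is a disc. ∎

## 8 Appendix: proof of Theorem 2

**Step 1.** *Upper bound.* If $m$ is independent of $z$, then (see [DKMO])
$$\int|\mathbf h|^2=t\int\Big(f(t|\xi|)\,|\hat m_3|^2+(1-f(t|\xi|))\frac{|\xi\cdot\hat m'|^2}{|\xi|^2}\Big)d\xi,\qquad f(s)=\frac{1-e^{-s}}s.$$
Since $f\le1$ and $1-f(s)\le s/2$, we have $E^{3d}(m)\le E_{\varepsilon,\eta}(m)$. This gives (iii).

**Step 2.** *Choice of a slice.* Let $E=E^{3d}(m)=O(\eta^{-1}L^{-3/2})$ and fix $O\Subset\Omega$. Choose $\lambda$ with $t\ll\lambda\ll\varepsilon$. Bars denote averages over $(0,t)$, and the subscript $\lambda$ denotes horizontal mollification.

Choose a slice $m^*=m(\cdot,z)$ with $\int_\Omega|\nabla m^*|^2\le t^{-1}\int|\nabla m|^2$. On $O$,
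$$\lambda^{-2}\|m^*-\bar m_\lambda\|_2^2+\|\nabla(m^*-\bar m_\lambda)\|_2^2\le CE.$$

**Step 3.** *The vertical component.* Test Maxwell's equation with $\varphi_\lambda(x)\psi(z)$, where $\varphi$ is supported in $O$, $\psi=z$ in the film, and $\psi$ decays linearly to zero within distance $\lambda$ of it. Integrate the term containing $m'$ by parts. This gives
$$\|(\bar m_3+\bar{\mathbf h}_3)_\lambda\|_{L^2(O)}\le C\big(t+\varepsilon\sqrt{t/\lambda}\big)\sqrt E=o(\varepsilon\sqrt E).$$
Therefore
$$\frac1{\varepsilon^2}\int_O(m_3^*)^2\le\frac1{t\varepsilon^2}\int_{\{0<z<t\}}|\mathbf h|^2+o(E).$$

**Step 4.** *The in-plane component.* Next use test functions that are constant across the film and even about its midplane. They show that $\bar m'\mathbf 1_\Omega+\bar{\mathbf h}'$ has a stray field $h$, in the sense of Section 4, with
$$\frac1\eta\int|h|^2\le\frac1{t\varepsilon^2}\int_{\{z\notin(0,t)\}}|\mathbf h|^2.$$
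Mollification preserves this bound. On $O$, the difference $G=(m^*)'-(\bar m'+\bar{\mathbf h}')_\lambda$ satisfies
$$\lambda^{-1}\|G\|_2^2+\lambda\|\nabla G\|_2^2\le C(\lambda+\varepsilon^2/\lambda)E=o(\eta E).$$
It has the stray field $(\psi'G,-\psi\,\nabla\cdot G)$, where now $\psi(z)=(1-z/\lambda)_+$.

Thus $m^*$ defines a configuration in $O$ with $\mu(O)\le(1+o(1))\eta L^{3/2}E$. Apply Proposition 1 and exhaust $\Omega$ by sets $O$. Finally, $\bar{\mathbf h}'$ and $h$ tend to zero in $L^2$, so the limit satisfies $\nabla\cdot(m'\mathbf 1_\Omega)=0$. This proves (i) and (ii). ∎
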